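# Spaces with an unconditional basis are ergodic or Hilbertian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the ergodicity conjecture of Ferenczi and Rosendal for Banach spaces with an unconditional basis. As a consequence, every separable Banach space which is not saturated with copies of $\ell_2$ is ergodic.

## 1. Introduction.

Banach spaces are real and separable, and subspaces are closed. The subspaces of a space $X$ carry the Effros Borel structure, generated by the sets $\{Y;\ Y\cap O\ne\emptyset\}$ with $O$ open. An infinite-dimensional space $X$ is called

- *ergodic* iff there is a Borel map $A\mapsto Y_A$ from $P(\omega)$ to the subspaces of $X$ such that $Y_A$ and $Y_B$ are isomorphic exactly when $A\triangle B$ is finite;
- *$\ell_2$-saturated* iff each of its infinite-dimensional subspaces contains a copy of $\ell_2$;
- *asymptotically Hilbertian* iff there is $D$ such that, for every $r$, some subspace of finite codimension has all its $r$-dimensional subspaces $D$-isomorphic to $\ell_2^r$.

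By Gowers [Go] and Komorowski and Tomczak-Jaegermann [KT], only $\ell_2$ is isomorphic to all its infinite-dimensional subspaces. Godefroy asked how many non-isomorphic subspaces the other spaces must have. Ferenczi and Rosendal [FR] conjectured that all of them are ergodic, and hence have $2^\omega$ such subspaces.

The conjecture is known for hereditarily indecomposable spaces [Ro], for asymptotically Hilbertian spaces [An2], for spaces failing some type $p<2$ or some cotype $q>2$ [Cu], and for Orlicz sequence spaces [RK]. Spaces not containing $\ell_2$ are known to have infinitely many non-isomorphic subspaces [An1]. As far as we know, the conjecture has remained open for spaces not containing $\ell_2$ and for spaces with an unconditional basis, even a symmetric one. More background can be found in [CRF].

We prove it for spaces with an unconditional basis in section 2. In section 3 we deduce it for Banach lattices and for all spaces which are not $\ell_2$-saturated. The general conjecture is not settled here.

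Our plan has a parallel in Brendle's work on porosity ideals [Br]. He attaches to $A\subseteq\omega$ a set which is constrained at the scales in $A$ and free at the others. A hole of a porous set occurs at a single scale, so it cannot be hidden by two almost disjoint sets of constraints. Hence few sets in a disjoint family cause trouble, and a recursion with side conditions finishes his proof. Our proof resembles his in two places. Our space $Y_A$ is constrained at the scales in $A$, and it is recognized one scale at a time. An argument with disjoint families, followed by a recursion, then provides room for the constraints.

Several ideas are borrowed. Placing planes across a few unconditional sequences is the method of [KT]. Averaging over signs is used in a similar way in [CK]. The cross-ratio is the classical invariant of four lines. Case 2 below is Anisca's argument [An2], and regarding the non-Hilbertian sets as the large ones follows [CRF].

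## 2. Proof of the main theorem.

We work in spaces $X$ with a normalized $1$-unconditional basis $(e_j)$. Vectors are identified with their coordinate sequences and multiplied coordinatewise, and $|x|_p$ is the $\ell_p$-norm. *Disjoint* vectors are understood to have finite, pairwise disjoint supports. A vector $x$ is *$\delta$-flat* iff $|x|_\infty\le\delta\|x\|$. For disjoint unit vectors $(y_k)$, let $d((y_k))$ be the least $d\in[1,\infty]$ such that
$$d^{-1}|a|_2\le\Big\|\sum_k a_ky_k\Big\|\le d\,|a|_2$$
for all finitely supported $a$. We use Khintchine's inequality in the form
$$\Big(\sum_k|h_k|^2\Big)^{1/2}\le\sqrt2\;\mathbb E\Big|\sum_k\epsilon_kh_k\Big|,\tag{1}$$
where $|\cdot|$ is a Hilbertian seminorm and the $\epsilon_k$ are independent random signs.

A *pattern* consists of pairwise disjoint finite sets $J_n$ $(n\in\omega)$ and, for each $n$, two subspaces $E_n^0,E_n^1$ of the same positive dimension supported in $J_n$. For $A\subseteq\omega$ put
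$$Y_A:=\overline{\rm span}\,\Big(\bigcup_{n\in A}E_n^1\cup\bigcup_{n\notin A}E_n^0\Big).$$
The pattern is *rigid* iff $\|U\|\|V\|>n$ whenever $n\notin B$ and the operators $U:E_n^1\to Y_B$ and $V:Y_B\to E_n^1$ satisfy $VU={\rm id}$.

**Theorem.** *Let $X$ have an unconditional basis and finite cotype, and assume that $X$ is not isomorphic to $\ell_2$. Then some space with a rigid pattern embeds isomorphically into $X$.*

**Corollary.** *Every Banach space with an unconditional basis is either ergodic or isomorphic to $\ell_2$.*

*Proof of Corollary from Theorem.* Spaces without finite cotype are ergodic by [Cu], and ergodicity passes from a subspace to the whole space. So consider a rigid pattern.

For open $O$, the set $\{A;\ Y_A\cap O\neq\emptyset\}$ is open. Hence $A\mapsto Y_A$ is Borel. If $A\triangle B$ is finite, then $Y_A$ and $Y_B$ have a common subspace of the same finite codimension, so they are isomorphic.

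For $n\in A$, restriction to $J_n$ is a norm one projection of $Y_A$ onto $E_n^1$. Thus, if $Y_A$ is isomorphic to a complemented subspace of $Y_B$, rigidity shows that $A\setminus B$ is finite. In particular, if $Y_A$ and $Y_B$ are isomorphic, then $A\triangle B$ is finite. $\square$

*Proof of Theorem.* Renorm $X$ so that the basis is normalized and $1$-unconditional. Finite cotype gives $q\geq2$ and $C_0\ge 1$ such that
$$\Big(\sum_l\|x_l\|^q\Big)^{1/q}\le C_0\Big\|\sum_lx_l\Big\|\qquad\text{for disjoint }x_l.\tag{2}$$

Let $I$ be finite and let $f_k^i$ $(k\in I,\ 1\le i\le4)$ be disjoint vectors. Write $\|a\|_i:=\|\sum_ka_kf_k^i\|$. Call this family a *$D$-quadruple* iff for every partition $I=I_1\cup\dots\cup I_4$ there are $i$ and $a\in\mathbb R^I$, supported in $I_i$, with
$$\|a\|_i>D\max_{i'\ne i}\|a\|_{i'}.\tag{3}$$
We may always assume that no $f_k^i$ vanishes. Indeed, an index $k$ with $f_k^i=0$ can be put into $I_i$, where it is of no help in (3), so it can be deleted. We say that $X$ is

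- *wide* iff for all $D$ and $j_0$ there is a $D$-quadruple supported beyond $j_0$;
- *diffuse* iff for every $D$ there is $N$ such that, for all $\delta>0$ and $j_0$, some sequence of at most $N$ disjoint $\delta$-flat unit vectors supported beyond $j_0$ has $d>D$.

We distinguish three cases.

**Case 1. $X$ is wide.**

We find a rigid pattern in $X$, without using (2). Put $\tau_n:=3+2^{-n}$ and define four functionals on the Euclidean plane by
$$\lambda_1^n(x,y)=x,\qquad\lambda_2^n(x,y)=y,\qquad\lambda_3^n(x,y)=x-y,\qquad\lambda_4^n(x,y)=x-\tau_ny.$$
Let $v_i^n$ be a unit vector in $\ker\lambda_i^n$.

Depending on their order, the four kernels have cross-ratio $\tau_n$ or a number at most $3/2$. Moreover, $\tau_n$ is isolated among the $\tau_m$. Note also that a $2\times2$ matrix with trace zero and three distinct invariant lines vanishes. Hence we can fix $\eta_n>0$ so small that the following hold.

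(A) Suppose that, for each $i\le4$, we are given a line through $0$ at distance at most $2\eta_n$ from $v_i^n$. Then these four lines are distinct, and for $m\ne n$ no linear automorphism maps them onto the lines $\ker\lambda_i^m$, in any order.

(B) If ${\rm tr}\,T=2$ and $|\lambda_i^n(Tv_i^n)|\le\eta_n$ for $i\le3$, then $\|T-{\rm id}\|\le1/2$.

Let $D_n:=240(n+1)/\eta_n$. Choose $D_n$-quadruples $(f_{n,k}^i)$ on pairwise disjoint finite sets $J_n$. Let $E_n^0$ be spanned by the $f^1_{n,k}$ and the $f_{n,k}^2$, and put
$$E_n^1:=\Big\{\sum_k\sum_{i\le4}\lambda_i^n(z_k)f_{n,k}^i;\ z_k\in\mathbb R^2\Big\}.$$

Assume that $n\notin B$, $VU={\rm id}$ and $\|U\|\|V\|\le n$. We identify a member of $E_n^1$ with $z=(z_k)$, and a functional on $E_n^1$ with a family $z^*=(z_k^*)$ of functionals on $\mathbb R^2$. Changing the signs of the $z_k$ is an isometry.

Similarly, each member of $Y_B$ has a unique expansion
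$$\sum_\nu\sum_{p\le4}\lambda_{\nu,p}(w_\nu)f_\nu^p,\qquad w_\nu\in\mathbb R^2.$$
Here $\nu$ runs over the pairs $(m,l)$, and $\lambda_{\nu,p}=\lambda_p^m$, except that $\lambda_{\nu,3}=\lambda_{\nu,4}=0$ when $m\notin B$. Thus $U$ and $V$ have $2\times2$ entries $U_{\nu k}$ and $V_{k\nu}$, and $\sum_\nu V_{k\nu}U_{\nu k}={\rm id}$ for each $k$.

For a functional $\varphi$ on the plane and $u\in\mathbb R^2$, let
$$c_\nu(\varphi,u):=\inf\Big\{\sum_p|x_p|\,|\lambda_{\nu,p}(u)|;\ \varphi=\sum_px_p\lambda_{\nu,p}\Big\}.$$
This is absolutely homogeneous in each variable. We claim that, for all $z$ and $z^*$,
$$\sum_{\nu,k}c_\nu(z_k^*V_{k\nu},U_{\nu k}z_k)\le4n\|z\|\|z^*\|.\tag{4}$$

To prove this, let $\|z\|=\|z^*\|=1$ and restrict $\nu$ to an arbitrary finite set. Put
$$\varphi_{\nu k}:=z_k^*V_{k\nu},\qquad s_{\nu,p}:=\Big(\sum_k|\lambda_{\nu,p}(U_{\nu k}z_k)|^2\Big)^{1/2}.$$
By (1) and unconditionality,
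$$\Big\|\sum_{\nu,p}s_{\nu,p}f_\nu^p\Big\|\le\sqrt2\;\mathbb E\|U((\epsilon_kz_k)_k)\|\le\sqrt2\,\|U\|.$$
Consider the Hilbertian seminorms
$$|\varphi|_\nu:=\min\Big\{\Big(\sum_px_p^2s_{\nu,p}^2\Big)^{1/2};\ \varphi=\sum_px_p\lambda_{\nu,p}\Big\}.$$
Given signs $\epsilon_k$, extend $(\epsilon_kz_k^*)_k\circ V$ to $x^*\in X^*$ with $\|x^*\|\le\|V\|$. Then $\sum_k\epsilon_k\varphi_{\nu k}=\sum_px^*(f_\nu^p)\lambda_{\nu,p}$, whence
$$\sum_\nu\Big|\sum_k\epsilon_k\varphi_{\nu k}\Big|_\nu\le\sum_{\nu,p}|x^*(f_\nu^p)|\,s_{\nu,p}\le\sqrt2\,n.$$
Averaging over the signs and using (1) again, we get $\sum_\nu(\sum_k|\varphi_{\nu k}|_\nu^2)^{1/2}\le2n$. Finally, let $(x_{\nu kp})_p$ attain the minimum defining $|\varphi_{\nu k}|_\nu$. Two applications of Cauchy–Schwarz give
$$\sum_kc_\nu(\varphi_{\nu k},U_{\nu k}z_k)\le\sum_{p\le4}s_{\nu,p}\Big(\sum_kx_{\nu kp}^2\Big)^{1/2}\le2\Big(\sum_k|\varphi_{\nu k}|_\nu^2\Big)^{1/2}.$$
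This proves (4).

From now on we omit the superscript $n$. Put
$$\gamma_i(k):=\sum_\nu c_\nu(\lambda_iV_{k\nu},U_{\nu k}v_i).$$
Given $i$ and $a$, take a norm one functional norming $\sum_ka_kf^i_{n,k}$, and let $b_k$ be its value at $f^i_{n,k}$. For $z_k^*:=b_k\lambda_i$ we have $\|z^*\|\le1$. For $z_k:=a_kv_i$ we have $\|z\|\le15\max_{i'\ne i}\|a\|_{i'}$, because $\lambda_i(v_i)=0$ and $\|\lambda_{i'}\|\le5$. So (4) yields
$$\sum_k|a_kb_k|\,\gamma_i(k)\le\frac{\eta_nD_n}4\max_{i'\ne i}\|a\|_{i'}.$$
Since $\|a\|_i\le\sum_k|a_kb_k|$, no $a$ supported in $\{k;\ \gamma_i(k)\ge\eta_n/4\}$ satisfies (3) with $D=D_n$. Therefore these four sets do not cover the index set. Fix $k$ outside them, so that $\sum_i\gamma_i(k)<\eta_n$.

The numbers $\rho_\nu:=\frac12{\rm tr}(V_{k\nu}U_{\nu k})$ add up to $1$. Hence some $\nu=(m,l)$ satisfies
$$\sum_ic_\nu(\lambda_iV_{k\nu},U_{\nu k}v_i)<\eta_n|\rho_\nu|.$$
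Let $T:=V_{k\nu}U_{\nu k}/\rho_\nu$ and $\mu_p:=\lambda_{\nu,p}U_{\nu k}$. For each $i$ we obtain scalars $x_p$ with
$$\lambda_iT=\sum_px_p\mu_p\qquad\text{and}\qquad\sum_p|x_p|\,|\mu_p(v_i)|<\eta_n.$$
In particular (B) applies to $T$, so $\sum_p|x_p|\|\mu_p\|\ge\|\lambda_iT\|\ge1/2$. Consequently there is $p(i)$ with
$$|\mu_{p(i)}(v_i)|<2\eta_n\|\mu_{p(i)}\|.$$
This says that $\ker\mu_{p(i)}$ is a line at distance less than $2\eta_n$ from $v_i$.

By (A) these four lines are distinct. It follows that $i\mapsto p(i)$ is a permutation, that $U_{\nu k}$ is invertible, and that no $\lambda_{\nu,p}$ vanishes. Thus $m\in B$, and so $m\ne n$. But $U_{\nu k}$ maps the four lines onto the lines $\ker\lambda_p^m$, contrary to (A). The pattern is rigid.

**Case 2. $X$ is not diffuse.**

We first show that for all $\delta>0$, $D$ and $j_0$, some finite sequence of disjoint $\delta$-flat unit vectors beyond $j_0$ has $d>D$. Assume otherwise, and fix an integer $L$ with $2C_0L^{-1/q}\le\delta$.

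Let $x$ be finitely supported beyond $j_0$. Cut each of the sets $\{j;\ 2^{-r-1}|x|_\infty<|x_j|\le2^{-r}|x|_\infty\}$ into groups of size $L$ and a remainder of size less than $L$. This gives $x=x'+\sum_lx_l$, where the $x_l$ correspond to the groups and $|x'|_1\le2L|x|_\infty$. By (2), each $x_l$ is $\delta$-flat. Also, $\|x_l\|$ and $|x_l|_2$ agree up to a factor $\sqrt L$. Hence $\|x\|$ and $|x|_2$ agree up to a factor $D\sqrt L+2L$. So $X$ is isomorphic to $\ell_2$, a contradiction.

Concatenating such sequences, we get disjoint unit vectors $w_k$ with $|w_k|_\infty\to0$ and $d((w_k))=\infty$. Let $W_l$ be the closed span of $\{w_k;\ k\ge l\}$. Every vector of $W_l$ is $\sup_{k\geq l}|w_k|_\infty$-flat. Since $X$ is not diffuse, there is $D$ such that for every $N$, and all large $l$, each sequence of at most $N$ disjoint unit vectors in $W_l$ has $d\le D$.

An $r$-dimensional subspace of $W_l$ is $2$-isomorphic to a subspace of the span of at most $N(r)$ disjoint vectors of $W_l$. [Truncate an Auerbach basis $x_1,\dots,x_r$, and group the coordinates by the approximate values of the quotients $x_i/\sum_{i'}|x_{i'}|$.] So there is $l(r)$ such that all subspaces of $W_{l(r)}$ of dimension at most $r$ are $2D^2$-isomorphic to Euclidean spaces.

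Now choose $E_0^1,E_0^0,E_1^1,E_1^0,\dots$ spanned by successive finite sets of $w_k$'s. Put $R_n:=\sum_{m<n}\dim E_m^1$. We require the Banach–Mazur distance from $E_n^1$ to Euclidean space to exceed $n(\sqrt{R_n}+2D^2)$. This is possible because, by the parallelogram law, that distance is at least the value of $d$ for the spanning vectors. We take $E_n^0$ of the same dimension as $E_n^1$, and place it, together with all later spaces, in $W_{l(\dim E_n^1)}$.

Let $n\notin B$ and $VU={\rm id}$. Split $Y_B$ into its first $n$ summands and the rest. Then the identity of $E_n^1$ factors through a Hilbert space with constant at most $\|U\|\|V\|(\sqrt{R_n}+2D^2)$. Thus $\|U\|\|V\|>n$, and the pattern is rigid.

**Case 3. $X$ is diffuse and not wide.**

Discarding finitely many coordinates, fix $D\ge1$ such that $X$ has no $D$-quadruple. We shall embed a wide space into $X$; by Case 1 this suffices. The idea is to turn flat vectors into Euclidean spaces by means of random signs. The difficulty is to control infinitely many of these spaces together.

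Let $\chi=(\chi_j)$ be independent $\{0,1\}$-valued variables of mean $p$. Applying (2) to a random partition into $L$ pieces, we see that
$$\mathbb E\|\chi x\|\le C_0L^{-1/q}\|x\|\qquad\text{if }p\le1/L.\tag{5}$$
We also need a concentration estimate.

$(*)$ *For all $N$ and $\eta>0$ there is $\delta>0$ with the following property. If $x$ is finitely supported, $\|x\|\le N$, $|x|_\infty\le\delta$, and $\Phi:X\to\mathbb R$ is $1$-Lipschitz, then $\mathbb E|\Phi(\chi x)-\mathbb E\Phi(\chi x)|\le\eta$ for every $p$.*

To see this, write $\chi_j=1_{[0,p]}(\xi_j)$ with $\xi_j$ independent and uniform in $[0,1]$. Let $\psi:[0,1]\to[0,1]$ be $L$-Lipschitz and equal to $1_{[0,p]}$ outside $(p,p+1/L)$. By (5),
$$\mathbb E\|\chi x-\psi(\xi)x\|\le C_0NL^{-1/q}.$$
If $|h|_2\le1$ and $\rho>0$, at most $\rho^{-2}$ coordinates of $h$ exceed $\rho$ in modulus. Hence $\|hx\|\le\rho N+\delta\rho^{-2}$. So $\xi\mapsto\Phi(\psi(\xi)x)$ has Euclidean Lipschitz constant at most $L(\rho N+\delta\rho^{-2})$. By the Poincaré inequality on the cube, this number also bounds its standard deviation. The expectation in $(*)$ is therefore at most
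$$2C_0NL^{-1/q}+L(\rho N+\delta\rho^{-2}).$$
Choosing $L$, then $\rho$, then $\delta$, we obtain $(*)$.

*The blocks.* We recursively choose pairwise disjoint finite index sets $H_m$ and disjoint unit vectors $y_k$ $(k\in H_m)$. At stage $m$, let $N_m$ witness diffuseness for the constant $m+1$. Choose an integer $r_m\ge4(m+1)N_m^3$ larger than the preceding ones, and put
$$\zeta_m:=2^{-r_m},\qquad\Omega_m:=\{-1,1\}^{r_m}.$$
We give $\Omega_m$ the uniform probability $\mathbb P$. Then take $\delta_m$-flat vectors $y_k$, supported beyond the earlier ones, with $|H_m|\le N_m$ and $d((y_k)_{k\in H_m})>m+1$. It remains to specify $\delta_m$.

Let $G_m$ be the set of all $\sum_{k\in H_m}a_ky_k$ whose coefficients are multiples of $\zeta_m/N_m$ in $[0,1]$. Let $P_m$ be the finite set of pairs $(u,v)$ such that $v\in G_0+\dots+G_{m-1}$ and $u$ is the restriction of $v$ to some set of coordinates. (Thus $P_0=\{(0,0)\}$.) An *$m$-task* consists of

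- an integer $t$ with $1\le t\le r_m$;
- a pair $(u,v)\in P_m$ and a vector $x\in G_m$;
- a family $S=(S_k)_{k\in H_m}$ of subsets of $\Omega_m$, each of measure $2^{-t}$.

The number of $m$-tasks has a bound $T_m$ which is known before the vectors of stage $m$ are chosen. Let $\delta_m$ be given by $(*)$ for $N=N_m$ and $\eta=\zeta_m/(2T_m(2^{r_m}+3))$.

Put $H:=\bigcup_mH_m$. The sets $B\subseteq H$ with $\sup_md((y_k)_{k\in B\cap H_m})<\infty$ form a proper ideal containing the finite sets. Fix an ultrafilter $\mathcal U$ on $H$ disjoint from this ideal. For $B\subseteq H$, let $G(B)$ consist of the members of $\bigcup_mG_m$ whose coefficients vanish outside $B$.

*The value functions.* Fix $t\ge1$, and let $\chi$ have mean $2^{-t}$. For ordinals $\alpha$ define $F_\alpha^t:X\times X\to[0,1]$ as follows. Let $F_0^t(u,v):=\min(\|u\|,1)$ if $\|v\|\le1$, and $F_0^t(u,v):=0$ otherwise. Let
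$$F_{\alpha+1}^t(u,v):=\inf_{B\in\mathcal U}\ \sup_{x\in G(B)}\mathbb E\,F_\alpha^t(u+\chi x,v+x),$$
and take suprema at limit ordinals.

Each of these functions is $1$-Lipschitz in $u$. They increase with $\alpha$, since $0\in G(B)$. Hence they are eventually equal to a function $F^t$, which satisfies
$$F^t(u,v)=\inf_{B\in\mathcal U}\ \sup_{x\in G(B)}\mathbb E\,F^t(u+\chi x,v+x).\tag{6}$$

*The labels.* To each $j$ in the support of a vector $y_k$, $k\in H_m$, we shall assign a label $\theta(j)\in\Omega_m$. Given $x=\sum_ka_ky_k$ and sets $S=(S_k)$, write
$$x_S:=\sum_ka_k(1_{S_k}\circ\theta)\,y_k.$$
We claim that the labels can be chosen so that every $m$-task satisfies

(a) $\mathbb E\,F_\alpha^t(u+\chi x,v+x)\le F_\alpha^t(u+x_S,v+x)+2\zeta_m$ for all $\alpha$;

(b) $F^t(u+x_S,v+x)\le\mathbb E\,F^t(u+\chi x,v+x)+\zeta_m$;

(c) $\|x_S\|\le C_02^{-t/q}\|x\|+\zeta_m$.

Choose the labels of stage $m$ independently and uniformly. The value functions do not depend on the labels, and $x_S$ has the distribution of $\chi x$.

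Fix a task. For each multiple $c$ of $\zeta_m$ in $[0,1]$, let $\alpha_c$ be the least $\alpha$, if there is one, with $\mathbb E F_\alpha^t(u+\chi x,v+x)\ge c$. Apply $(*)$ to the functions $F^t_{\alpha_c}(u+\cdot\,,v+x)$, to $F^t(u+\cdot\,,v+x)$, and to the norm. These are at most $2^{r_m}+3$ functions for each task. By Markov's inequality and the choice of $\delta_m$, some labelling puts the values of all of them at $x_S$ within $\zeta_m$ of their means, for all $m$-tasks at once.

This gives (b) and, by (5), also (c). For (a), let $c$ be the largest multiple of $\zeta_m$ not exceeding its left side. Then $\alpha_c\le\alpha$, so
$$F_\alpha^t(u+x_S,v+x)\ge F^t_{\alpha_c}(u+x_S,v+x)\ge c-\zeta_m,$$
as required. We fix such labels for all $m$.

**Main Observation.** *For every $t\geq 1$ we have $F^t(0,0)\le12\,C_0D\,2^{-t/q}$.*

*Proof of Main Observation.* Let $H'$ be the union of the $H_m$ with $r_m\ge t$; it is cofinite in $H$. For $\sigma\in\{-1,1\}^t$ and $v\in{\rm span}\{y_k;\ k\in H'\}$, let $v^\sigma$ be the restriction of $v$ to the coordinates whose label begins with $\sigma$. The $2^t$ vectors $v^\sigma$ are disjoint and add up to $v$.

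Fix $\sigma$ and $B\in\mathcal U$ with $B\subseteq H'$. Let
$$M:=\sup\{\|v^\sigma\|;\ v\in{\rm span}\{y_k;\ k\in B\},\ \|v\|\le1\}.$$
We show by induction on $\alpha$ that
$$F_\alpha^t(v^\sigma,v)\le M+2\sum_{m'\ge m}\zeta_{m'}\tag{7}$$
for all $m$ and all $v\in G_0+\dots+G_{m-1}$ with coefficients supported in $B$.

Only the successor step needs an argument. In the definition of $F^t_{\alpha+1}$ use the set $B':=B\cap\bigcup_{m'\ge m}H_{m'}$, which belongs to $\mathcal U$. The vector $x=0$ is covered by the induction hypothesis. Any other $x\in G(B')$ lies in some $G_{m'}$ with $m'\ge m$, and (a) gives
$$\mathbb E\,F_\alpha^t(v^\sigma+\chi x,v+x)\le F_\alpha^t((v+x)^\sigma,v+x)+2\zeta_{m'}.$$
Now apply the induction hypothesis to $v+x$ and $m'+1$. This proves (7). Taking $v=0$ and letting $m\to\infty$, we get $F^t(0,0)\le M$.

Suppose the Observation fails, and choose $\epsilon$ with $12\,C_0D\,2^{-t/q}<\epsilon<F^t(0,0)$. Call $v\in{\rm span}\{y_k;\ k\in H'\}$ a *witness for $\sigma$* iff $\|v\|\le1$ and $\|v^\sigma\|>\epsilon$. We have just seen that every $B\in\mathcal U$ carries a witness for every $\sigma$. By (2), the set
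$$\Gamma(v):=\{\sigma';\ \|v^{\sigma'}\|>\epsilon/D\}$$
has at most $L:=(C_0D/\epsilon)^q$ elements for each witness $v$.

There are only finitely many candidates for $\Gamma(v)$, and $\mathcal U$ is a filter. Hence for each $\sigma$ there is one set $\Gamma_\sigma$ such that every $B\in\mathcal U$ carries a witness $v$ for $\sigma$ with $\Gamma(v)=\Gamma_\sigma$.

Join each $\sigma$ to the other members of $\Gamma_\sigma$. The resulting graph has average degree at most $2L$, and it has $2^t\ge12L\ge4(2L+1)$ vertices. By Turán's theorem there are four distinct, pairwise non-adjacent vertices $\sigma_1,\dots,\sigma_4$. Put $f_k^i:=y_k^{\sigma_i}$ for $k\in H'$.

Given any partition $H'=I_1\cup\dots\cup I_4$, some $I_i$ belongs to $\mathcal U$. It carries a witness $v=\sum_ka_ky_k$ for $\sigma_i$ with $\Gamma(v)=\Gamma_{\sigma_i}$. Thus
$$\|a\|_i>\epsilon\ge D\max_{i'\ne i}\|a\|_{i'}.$$
By compactness of $4^{H'}$, finitely many witnesses suffice for all partitions. So a finite part of $(f_k^i)$ is a $D$-quadruple, contrary to the choice of $D$. $\square$

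*Conclusion.* Let $m_{-1}:=-1$. We recursively choose $m_0<m_1<\dots$ and sets $K_s\subseteq H_{m_s}$. At step $s$, use (6) to find $B\in\mathcal U$ such that
$$\mathbb E\,F^t(u+\chi x,v+x)\le F^t(u,v)+2^{-s}\tag{8}$$
for all $1\le t\le s$, all $(u,v)\in P_{m_{s-1}+1}$ and all $x\in G(B)$. Then pick $m_s>m_{s-1}$ such that $K_s:=B\cap H_{m_s}$ satisfies
$$d((y_k)_{k\in K_s})>s+1.\tag{9}$$
Note that $r_{m_s}\ge s$. Put $K:=\bigcup_sK_s$ and
$$\beta_t:=F^t(0,0)+tC_02^{-t/q}+(t+6)2^{-t}.$$
By the Main Observation, $\sum_t\beta_t<\infty$. We claim that
$$\|x_S\|\le\beta_t\|x\|\tag{10}$$
whenever $x\in{\rm span}\{y_k;\ k\in K\}$ and all $S_k$ have measure at most $2^{-t}$.

We may assume that $\|x\|\le1$ and that $x$ has nonnegative coefficients. In blocks with $r_m<t$ the $S_k$ are empty, and we delete these blocks from $x$. In the other blocks we enlarge the $S_k$ to have measure exactly $2^{-t}$. Round the coefficients of $x$ down, so that $x$ becomes $\sum_sx_s$ with $x_s\in G_{m_s}$. This changes $x_S$ by at most $\sum_{r_m\ge t}\zeta_m\le2\cdot2^{-t}$.

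By (c), the terms with $s<t$ contribute at most $t(C_02^{-t/q}+2^{-t})$. Let $u:=\sum_{s\ge t}(x_s)_S$ and $v:=\sum_{s\ge t}x_s$. Build up $(u,v)$ from $(0,0)$ one term at a time. By (b) and (8), the term with index $s$ raises $F^t$ by at most $2\cdot2^{-s}$. Since $\|u\|\le\|v\|\le1$, we obtain
$$\|u\|=F_0^t(u,v)\le F^t(u,v)\le F^t(0,0)+4\cdot2^{-t}.$$
This proves (10).

We can now build the Euclidean spaces. Among the $r_m$ coordinates of $\Omega_m$ choose $4N_m^3$ disjoint groups of size $m+1$. Let $g_{m,l}$ be the sum of the $l$-th group, divided by $\sqrt{m+1}$. For $k\in K\cap H_m$ and $b_k\in\mathbb R^{4N_m^3}$, put $h_k:=\sum_lb_k(l)g_{m,l}$. For finitely supported families $(b_k)$ we compare the two vectors
$$w:=\sum_k(h_k\circ\theta)\,y_k\qquad\text{and}\qquad x:=\sum_k|b_k|_2\,y_k.$$

Hoeffding's inequality gives $\mathbb P(|h_k|>t|b_k|_2)\le2e^{-t^2/2}\le2^{-t}$ for $t\ge3$. Moreover,
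$$|h_k|\le|b_k|_2\Big(3+\sum_{t\ge3}1_{\{|h_k|>t|b_k|_2\}}\Big).$$
Hence (10) yields $\|w\|\le(3+\sum_{t\ge3}\beta_t)\|x\|$.

For the lower bound, fix $t$ with $\beta_t\le1/2$ and let $c:=2^{-t-1}$. By the Berry–Esseen theorem, the set $S_k:=\{|h_k|<c|b_k|_2\}$ has measure at most $c+2(m+1)^{-1/2}$. After discarding finitely many $K_s$, this is at most $2^{-t}$. Then (10) gives
$$\|w\|\ge c\,\|x-x_S\|\ge\frac c2\,\|x\|.$$

Let $Z$ be the completion of the space of these families $(b_k)$ under the norm $\|\sum_k|b_k|_2\,y_k\|$. We have shown that $Z$ embeds into $X$. The unit vectors of the Euclidean spaces form a normalized $1$-unconditional basis of $Z$. It remains to check that $Z$ is wide.

Fix one of the remaining $K_s$ and let $I:=K_s^4$. For $\kappa\in I$ and $i\le4$, let $f_\kappa^i$ be a basis vector of the Euclidean space attached to $\kappa_i$. These vectors can be chosen distinct, since each space has dimension at least $4|K_s|^3$. Then
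$$\|a\|_i=\Big\|\sum_{k\in K_s}\Big(\sum_{\kappa_i=k}a_\kappa^2\Big)^{1/2}y_k\Big\|.$$
Suppose a partition $I_1,\dots,I_4$ shows that this family is not a $D'$-quadruple. Let $b\in\mathbb R^{K_s}$ be nonnegative with $|b|_2=1$, and put $y:=\sum_kb_ky_k$.

First take a positive norming functional $y^*$ for $y$, and define a probability on $K_s$ by $\mu(k):=b_ky^*(y_k)/\|y\|$. Some $I_i$ has $\mu^4$-measure at least $1/4$. So it has $\mu$-measure at least $1/4$ on some line in direction $i$. Let $a_\kappa:=b_{\kappa_i}$ on the intersection of $I_i$ with this line, and $a_\kappa:=0$ elsewhere. Then $\|a\|_i\ge\|y\|/4$, while $\|a\|_{i'}=|a|_2\le1$ for $i'\ne i$. Hence $\|y\|\le4D'$.

Next let $\mu(k):=b_k^2$. Some $I_i$ has $\mu^3$-measure at least $1/4$ on some hyperplane $\{\kappa;\ \kappa_i=k\}$. Let $a_\kappa:=\prod_{i'\ne i}b_{\kappa_{i'}}$ on the intersection of $I_i$ with this hyperplane, and $a_\kappa:=0$ elsewhere. Then $\|a\|_i=|a|_2\ge1/2$, while $\|a\|_{i'}\le\|y\|$ for $i'\ne i$. Hence $\|y\|\ge1/(2D')$.

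Thus $d((y_k)_{k\in K_s})\le4D'$. By (9), the part of $Z$ attached to $K_s$ therefore contains an $(s+1)/4$-quadruple. So $Z$ is wide, and Case 1 gives a rigid pattern in $Z$. This completes the proof of the Theorem. $\square$

## 3. Ergodicity and saturation.

By the Corollary, every normalized unconditional basic sequence in a non-ergodic space is equivalent to the unit vector basis of $\ell_2$. This has two further consequences.

**Corollary.** *(i) Every infinite-dimensional Banach space is ergodic or $\ell_2$-saturated.*

*(ii) Every infinite-dimensional Banach lattice is ergodic or isomorphic to $\ell_2$.*

*Proof.* (i) By Gowers' dichotomy [Go], each infinite-dimensional subspace contains a hereditarily indecomposable space or an unconditional basic sequence. Hereditarily indecomposable spaces are ergodic [Ro]. So in a non-ergodic space the second alternative always holds, and the sequence spans a copy of $\ell_2$.

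(ii) Normalized disjoint sequences in a lattice are unconditional. So in a non-ergodic lattice they are all equivalent to the basis of $\ell_2$. In particular none of them spans $c_0$, and the lattice is order continuous. An order continuous lattice whose normalized disjoint sequences are all equivalent to the basis of $\ell_2$ is isomorphic to a space $L_2(\mu)$ [LT, section 1.b]. $\square$

Recall that a space is *minimal* iff it embeds into each of its infinite-dimensional subspaces. By (i), every minimal space other than $\ell_2$ is ergodic.

Under the hypotheses of the Theorem we also get a counterpart of the family in [Br]. If $\langle A_\alpha;\ \alpha<2^\omega\rangle$ are almost disjoint infinite sets, then none of the spaces $Y_{A_\alpha}$ is isomorphic to a complemented subspace of another.

It was conjectured in [CRF] that every non-ergodic space which is not isomorphic to $\ell_2$ has a non-Hilbertian subspace with an unconditional basis. Our result makes this statement equivalent to the full conjecture of [FR]. Our proof needs unconditionality in (4), to handle operators which spread $E_n^1$ over many later blocks. We do not know how to do without it. For instance, is every non-trivial twisted sum of two Hilbert spaces ergodic?
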